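# Online edge coloring with a square-root number of extra colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every $n$-vertex graph of maximum degree $\Delta$ can be edge-colored by a deterministic online algorithm, under adversarial edge arrivals, with
$$\Delta+O\big(\sqrt{\Delta\log n}\,\log(2+\Delta/\log n)\big)$$
colors. The previous additive term for deterministic algorithms was $O(\Delta^{15/16}\log^{1/16}n)$, and for randomized algorithms it was at least $\Delta^{3/4}$. We also show that deterministic algorithms need $\Delta+\Omega(\sqrt{\Delta\log n})$ colors when $\log n\le\Delta\le n^{0.99}$. In this range our additive term is therefore optimal up to one logarithmic factor.

## 1. Introduction

The edges of a simple $n$-vertex graph of maximum degree at most $\Delta$ arrive one at a time. Both $n$ and $\Delta\ge2$ are known. Each edge must be colored on arrival, irrevocably, and differently from all adjacent edges. An algorithm for this model also handles vertex arrivals.

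An *oblivious* adversary fixes the input in advance, and an *adaptive* adversary sees the algorithm's past random choices. Logarithms are natural.

### Previous results

The greedy algorithm uses $2\Delta-1$ colors. Bar-Noy, Motwani and Naor [1] showed that this is optimal for small $\Delta$. For $\Delta=\omega(\log n)$, Saberi and Wajc [2] obtained $(1.897+o(1))\Delta$ colors under vertex arrivals. Kulkarni, Liu, Sah, Sawhney and Tarnawski [3] then obtained $(\frac e{e-1}+o(1))\Delta$ colors under edge arrivals.

The best results known to us are due to Blikstad, Svensson, Vintan and Wajc:

- a randomized algorithm using $\Delta+O(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n)$ colors against oblivious adversaries [4];
- an online matching algorithm that matches each edge with probability at least $1/(\Delta+O(\Delta^{3/4}\log^{1/2}\Delta))$ [4];
- a deterministic algorithm using $\Delta+O(\Delta^{15/16}\log^{1/16}n)$ colors [5];
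- a randomized algorithm using $(1+o(1))\Delta$ colors against oblivious adversaries as soon as $\Delta=\omega(\sqrt{\log n})$ [5].

For large $\Delta$, the known lower bound on the additive term is $\Omega(\sqrt\Delta)$, both for matching and for coloring [6, 7].

### New results

**Theorem 1.** There is a deterministic online edge-coloring algorithm that uses
$$\Delta+O\Big(\sqrt{\Delta\log n}\cdot\log\Big(2+\frac{\Delta}{\log n}\Big)\Big)$$
colors. A randomized algorithm achieves the same bound against adaptive adversaries with probability at least $1-n^{-9}$. After initialization, it uses $O(\Delta\log\Delta)$ arithmetic operations per edge.

**Theorem 2.** If $n\ge4\Delta$, every deterministic online algorithm uses, on some input, at least
$$\Delta-1+\min\Big\{\frac\Delta2,\ \sqrt{\frac\Delta2\log\frac n{4\Delta}}\Big\}$$
colors. This holds even for bipartite graphs with one-sided vertex arrivals.

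Against oblivious adversaries the dependence on $n$ improves.

**Theorem 3.** Let $L=\log\Delta+\sqrt{\log n}$. Against oblivious adversaries, a randomized online algorithm uses $\Delta+O\big(\sqrt{\Delta L}\,\log(2+\Delta/L)\big)$ colors with probability at least $1-n^{-9}$.

**Theorem 4.** Against oblivious adversaries, an online matching algorithm matches every edge with probability at least $1/\big(\Delta+O(\sqrt\Delta\log^{3/2}\Delta)\big)$.

In all three upper bounds the exponent $1/2$ of $\Delta$ is optimal. We do not close the remaining logarithmic gaps. As in [5], the deterministic algorithm comes from a game-theoretic argument, and we do not claim that it is efficient.

### Approach

We borrow three ideas from [4, 5]:

- weighting a free color by the inverse of its survival probability along the execution, which makes the weights martingales;
- taking a union bound over potential neighborhoods;
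- for Theorem 3, bounding the number of failed vertices in a neighborhood.

The new ingredient is feedback. Each vertex tracks how far each color has run ahead of a common baseline. It slightly slows every color that is ahead, and it withholds a small mass of the colors that are furthest ahead. Both corrections are scaled so that the other endpoint can afford them.

We prove one mixing inequality for the weights of a vertex's neighbors (Section 3). Given that inequality, the analysis of the feedback is deterministic (Section 4). Section 5 deduces that the weights stay bounded until very few colors remain.

## 2. The core process

Fix a finite simple *host graph* $\Gamma$ of maximum degree at most $D$, where $D\ge\Delta$. An adaptive adversary presents distinct edges of $\Gamma$, at most $\Delta$ at each vertex. We may assume that the adversary is deterministic. The process does not need to know the edges of $\Gamma$.

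Let $L\ge10\log(2D)$ be an integer, and put
$$K=1000,\qquad a=\sqrt{L/\Delta},\qquad \ell=\log(1/a),$$
$$\delta=Ka,\qquad \eta=K^2a\ell,\qquad \varepsilon=K^3a\ell,\qquad q=\lceil2\varepsilon\Delta\rceil,\qquad N=\Delta+2q.$$
Through Section 5 we assume $a\le a_0$, where the absolute constant $a_0$ is small enough to ensure $\ell\ge1$ and $\varepsilon\le1/10$. Then
$$N\le2\Delta,\qquad L\le a^2N\le\varepsilon N\le q,\qquad \frac1{N\varepsilon}\le\frac a{K^3},\qquad q=O\big(\sqrt{\Delta L}\log(\Delta/L)\big).\tag{1}$$

### State and draws

The palette is $[N]$. Each vertex $v$ keeps:

- a set $S_v$ of free colors, initially $[N]$;
- numbers $F_{vc}$, initially $1$;
- *balances* $g_{vc}$, initially $0$.

Write
$$r_v=\frac{|S_v|}N,\qquad W_{vc}=\frac{\mathbf 1[c\in S_v]}{F_{vc}}.$$

A *draw* involves one or two vertices and a probability vector $p$ supported on their common free colors. It samples a color $c^*$ from $p$. Each participating vertex $v$ multiplies every $F_{vc}$ by $1-p_c$ and removes $c^*$ from $S_v$. Thus each $W_{vc}$ is a martingale.

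Before any edge arrives, each vertex $v$ makes $q$ draws alone, each uniform on its current set $S_v$. The removed colors form its *reserve* $R_v$, which is used only for Theorem 3. During these draws, $F_{vc}=r_v$ for all $c\in S_v$.

A vertex will take part in at most $q+\Delta$ draws, so always $r_v\ge q/N\ge\varepsilon$.

### Processing an edge $uv$

Vertices start *active* and may permanently *retire*. If $u$ or $v$ is retired, the edge is left uncolored and nothing changes. Otherwise do the following.

1. **Overlap test.** Let $Z=\frac1N\sum_cW_{uc}W_{vc}$. If $|Z-1|>1/2$, retire both endpoints, leave the edge uncolored, and stop.

2. **Feedback.** Order $S_v$ by nonincreasing $g_{vc}$. Choose $\phi_{vc}\in[0,1]$ to be $0$ on an initial segment, possibly fractional on the next color, and $1$ on the rest, so that
$$\frac1N\sum_{c\in S_v}(1-\phi_{vc})W_{uc}=\delta\min\{1,r_v/r_u\}.\tag{2}$$
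For $c\in S_v$ put
$$\psi_{vc}=\phi_{vc}\Big(1-\frac{2\delta}{r_u}\mathbf 1[g_{vc}>0]\Big),$$
and put $\psi_{vc}=1$ for $c\notin S_v$. Define $\psi_{uc}$ symmetrically.

3. **Normalization.** Let $p_c=\frac\lambda N W_{uc}W_{vc}\psi_{uc}\psi_{vc}$, with $\lambda$ chosen so that $\sum_cp_c=1$.

4. **Balances.** For each $c\in S_v$ set $g_{vc}\leftarrow\max\{-\delta,\ g_{vc}+h_c-\beta\}$, where
$$h_c=\frac\lambda NW_{uc}\psi_{vc},\qquad \beta=\frac\lambda N\Big(1-\frac\delta{r_u}+\frac\delta{r_v}\Big).$$
Update the balances of $u$ symmetrically.

5. **Draw.** Make a draw for $u$ and $v$ with vector $p$, and give the edge the sampled color.

6. **Weight test.** Retire each endpoint $y$ that now has $W_{yc}>6/r_y$ for some $c$.

The resulting partial coloring is proper.

### The steps are well defined

An active vertex satisfies $W_{vc}\le6/r_v$. After the overlap test is passed,
$$\frac1N\sum_{c\in S_v}W_{uc}\ge\frac{r_vZ}6\ge\frac{r_v}{12}\ge\frac{\delta r_v}{r_u},$$
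so (2) can be met. The mass removed by $v$ is
$$\frac1N\sum_cW_{uc}W_{vc}(1-\psi_{vc})\le Z\,\frac{2\delta}{r_u}+\frac6{r_v}\cdot\frac{\delta r_v}{r_u}\le\frac{10\delta}{r_u}.\tag{3}$$
The two endpoints together remove at most $20\delta/\varepsilon\le1/4$. Using (1), we obtain
$$\frac12\le\lambda\le4,\qquad p_c\le\frac{144}{N\varepsilon^2}\le\frac12,\qquad 0\le h_c\le\frac{24}{Nr_u}\le a,\qquad 0<\beta\le a.\tag{4}$$
In particular, a draw at most doubles a weight. So every vertex, active or retired, always satisfies
$$W_{vc}\le12/r_v.\tag{5}$$
The same bound holds for $W_{vc}/(1-p_c)$ just before a draw involving $v$.

## 3. Supermartingales and mixing

**Lemma 5.** Suppose $v$ takes part in a draw, with weights $W_c$ before it and $W'_c$ after it. Let the numbers $\theta_c$ be determined before the draw, and be all nonnegative or all nonpositive. Suppose that $1+\theta_cW_c/(1-p_c)>0$ for all $c$. Then, conditionally on the past,
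$$\mathbb E\prod_c(1+\theta_cW_c')\le\prod_c(1+\theta_cW_c).$$

*Proof.* Put $y_c=\theta_cW_c/(1-p_c)$ and $z_c=p_cy_c/(1+y_c)$. The left side is $(1-\sum_cz_c)\prod_c(1+y_c)$, and the right side is $\prod_c(1-z_c)\prod_c(1+y_c)$. The $z_c$ all lie in $[0,1]$ or are all nonpositive. In both cases $1-\sum_c z_c\le\prod_c(1-z_c)$. ∎

**Lemma 6.** Let $Y_1,\dots,Y_k$ be nonnegative supermartingales starting at $1$. Suppose they are attached to disjoint vertex sets, and each changes only at draws involving its own set. Then, for $\tau>0$, the probability that $\prod_iY_i$ ever reaches $e^{2\tau}$ is at most $e^{-\tau}$.

*Proof.* A draw involves at most two of the sets. By Cauchy–Schwarz, $\prod_iY_i^{1/2}$ is a supermartingale. Apply the maximal inequality for nonnegative supermartingales. ∎

For $B\ge1$ and $|s|B\le1$, let $\theta(s,B)=(e^{sB}-1)/B$. Writing $\theta=\theta(s,B)$, convexity gives $1+\theta w\ge e^{sw}$ for $0\le w\le B$. Also $\theta\le s+s^2B$. Hence
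$$\frac{1+\theta w}{1+\theta}\ge\exp\big(s(w-1)-s^2B\big)\qquad(0\le w\le B).\tag{6}$$

### Notation at one vertex

Fix $v$. Its *steps* $t=1,\dots,T$ are the edges $vu_t$ that the process colors, in order. Using the values just before step $t$, put
$$X_{tc}=W_{u_tc},\qquad r_t=r_{u_t},\qquad\rho_t=r_v,\qquad\mu_t=\min\{r_t,\rho_t\},\qquad\gamma_t=\mu_t/r_t\le1.$$
For a set $U$ of steps, write $\gamma(U)=\sum_{t\in U}\gamma_t$.

A *cell* is a pair $(t,c)$. A *strip* is a set of cells $I\times\{c\}$, where $I$ is a nonempty interval of steps.

Call $v$ **mixing** if the following holds for every $U\subseteq[T]$, all numbers $\alpha_t\in[0,4]$, every $m$, and every union $A$ of $m$ disjoint strips:
$$\Bigg|\sum_{\substack{(t,c)\in A\\t\in U}}\frac{\alpha_t(X_{tc}-1)}N\Bigg|\le\sum_{\substack{(t,c)\in A\\t\in U}}\frac{12a\,\alpha_t}{N\mu_t}+16a\big(\gamma(U)+m+L\big).\tag{7}$$
Since (7) holds simultaneously for all choices, we may choose $U$, $\alpha$ and $A$ after seeing the whole execution.

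**Lemma 7.** Each vertex is mixing with probability at least $1-e^{-L^2}$.

*Proof.* A *pattern* consists of:

- a sequence $(u_1,j_1),\dots,(u_k,j_k)$, where $k\ge1$, the $u_t$ are distinct $\Gamma$-neighbors of $v$, and $0\le j_t<N$;
- a union $A\subseteq[k]\times[N]$ of $m\ge1$ disjoint strips;
- a number $s=\pm2^ia$, with $i\ge0$ an integer, such that $|s|B_t\le1$ for all $t$, where $B_t=12/(1-j_t/N)$.

Fix a pattern and put $\theta_t=\theta(s,B_t)$. Let $Y_t$ be the process
$$\prod_{c:(t,c)\in A}\frac{1+\theta_tW_{u_tc}}{1+\theta_t},$$
stopped after the $j_t$-th draw involving $u_t$. Up to that time the weights of $u_t$ are at most $B_t$, by (5). By Lemma 5, $Y_t$ is a nonnegative supermartingale starting at $1$. By Lemma 6, except with probability $e^{-L(k+m+L)}$, we always have
$$\prod_tY_t<e^{2L(k+m+L)}.$$

For given $k$ and $m$ there are at most $2N(DN)^kN^{3m}$ patterns. Since $N\le2D$ and $e^{-L}\le(2D)^{-10}$, the total failure probability is at most
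$$2Ne^{-L^2}\sum_{k,m\ge1}(DNe^{-L})^k(N^3e^{-L})^m\le e^{-L^2}.$$

Assume that no pattern fails. A set $U'$ of actual steps gives a sequence as above, with $j_t=N(1-r_t)$. The restriction of a strip to $U'$ is empty or is a strip of that sequence. Apply (6) with both signs of $s$. For every union $A$ of $m$ disjoint strips we get
$$\Bigg|\sum_{\substack{(t,c)\in A\\t\in U'}}(X_{tc}-1)\Bigg|\le\sum_{\substack{(t,c)\in A\\t\in U'}}\frac{12s}{r_t}+\frac{2L(|U'|+m+L)}s,\tag{8}$$
provided that $s=2^ia$ satisfies $12s/r_t\le1$ for all $t\in U'$.

Now let $U$ be any set of steps. For $t\in U$, let $s_t$ be the largest number $2^ia$ that is at most $a/\gamma_t$. Then
$$\frac{12s_t}{r_t}\le\frac{12a}{\mu_t}\le1,\qquad \frac1{s_t}\le\frac{2\gamma_t}a.$$
Partition $U$ by the value of $s_t$ and sum (8) over the parts. Using $\sum_{i\ge0}(2^ia)^{-1}=2/a$ and $L\le a^2N$, we obtain
$$\Bigg|\sum_{\substack{(t,c)\in A\\t\in U}}\frac{X_{tc}-1}N\Bigg|\le\sum_{\substack{(t,c)\in A\\t\in U}}\frac{12a}{N\mu_t}+4a\big(\gamma(U)+m+L\big).$$
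Apply this to the sets $\{t\in U:\alpha_t>y\}$ and integrate over $y\in[0,4]$. This gives (7). ∎

## 4. The feedback at a mixing vertex

This section is deterministic. Fix an execution and a mixing vertex $v$.

A cell $(t,c)$ is *live* if $c\in S_v$ just before step $t$. For a live cell, let $g_c(t)$ and $g_c(t+1)$ be the balance of $c$ at $v$ before and after the step. Write $\lambda_t,\beta_t,h_{tc},\phi_{tc}$ for the quantities that $v$ uses in that step.

Put $d_{tc}=(1-\phi_{tc})X_{tc}/N\ge0$. By (2),
$$\sum_{c:\,(t,c)\text{ live}}d_{tc}=\delta\gamma_t.\tag{9}$$

The first lemma shows that no color gets far ahead of the baseline. Its proof is a halving argument of the kind familiar from online load balancing [8].

**Lemma 8.** All balances of $v$ are always at most $\eta$.

*Proof.* For an integer $i\ge0$, an *$i$-excursion* is a maximal strip of live cells with $g_c(t)>i\delta$. Let $U_i$ be the set of steps $t$ at which some live cell has $g_c(t)>i\delta$ and $h_{tc}>0$. Then $U_{i+1}\subseteq U_i$. Put $G_i=\gamma(U_i)+L$.

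Within an excursion the truncation at $-\delta$ has no effect, by (4). The balance therefore changes by
$$h_{tc}-\beta_t=\frac{\alpha_t(X_{tc}-1)}N-\Big(\beta_t-\frac{\alpha_t}N\Big)-\alpha_td_{tc},$$
where $\alpha_t=\lambda_t(1-2\delta/r_t)\in[1/4,4]$. Moreover,
$$\beta_t-\frac{\alpha_t}N=\frac{\lambda_t\delta}N\Big(\frac1{r_t}+\frac1{\rho_t}\Big)\ge\frac{12a\,\alpha_t}{N\mu_t}.$$

Let $A$ be a union of $m$ disjoint strips contained in $i$-excursions. Cells of $A$ with $t\notin U_i$ have $h_{tc}-\beta_t<0$. Applying (7) with $U=U_i$ to the other cells gives
$$\sum_{(t,c)\in A}(h_{tc}-\beta_t)\le16a(G_i+m)-\frac14\sum_{\substack{(t,c)\in A\\t\in U_i}}d_{tc}.\tag{10}$$

Call an $i$-excursion *tall* if it contains a cell with $g_c(t)>(i+1)\delta$. Let $m$ be the number of tall $i$-excursions. By (4), the balance is at most $i\delta+a$ at the start of an $i$-excursion, and at least $i\delta-a$ after its last step. We use (10) twice.

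First, let $A$ consist of the part of each tall excursion that precedes its first cell with $g_c(t)>(i+1)\delta$. The balance rises by at least $\delta-a$ along each such part. Thus $(\delta-a)m\le16a(G_i+m)$, which gives $m\le G_i$.

Second, let $A$ be the union of the whole tall excursions. The left side of (10) is then at least $-2am$. If $t\in U_{i+1}$, some color with balance above $(i+1)\delta$ has $\phi_{tc}>0$. By the order used in the feedback step, every color with $\phi_{tc}<1$ then has balance above $(i+1)\delta$, so its cell belongs to $A$. By (9) and (10),
$$\frac\delta4\,\gamma(U_{i+1})\le16aG_i+18am\le34aG_i.$$

It follows that $\gamma(U_{i+1})\le(\gamma(U_i)+L)/2$. Since $\gamma(U_0)\le N$, induction gives $\gamma(U_i)\le2^{-i}N+L$.

Take $i=\lceil2\log_2(1/a)\rceil\le4\ell$. Then $\gamma(U_i)\le2a^2N$. By (4), the positive increments within any one $i$-excursion sum to at most
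$$\sum_{t\in U_i}\frac{24}{Nr_t}=\sum_{t\in U_i}\frac{24\gamma_t}{N\mu_t}\le\frac{48a^2}\varepsilon\le a.$$
So no balance exceeds $i\delta+2a\le\eta$. ∎

Next we bound the loss caused by colors that fall behind. The *overflow* of a live cell is the amount added by the truncation:
$$f_{tc}=g_c(t+1)-\big(g_c(t)+h_{tc}-\beta_t\big)\ge0.$$
Its *waste* is
$$w_{tc}=f_{tc}+h_{tc}(1-\psi_{u_tc})\ge0,$$
where $\psi_{u_tc}$ is the factor used by $u_t$ at this step. Let $W_{vc}(t)$ denote the weight just before step $t$.

**Lemma 9.** $\displaystyle\sum_{(t,c)\text{ live}}W_{vc}(t)\,w_{tc}\le\eta N$.

*Proof.* Apply (3) with the endpoints exchanged. The second term of the waste contributes at most
$$\sum_t\frac{40\delta}{\rho_t}\le40\delta\sum_{j=q+1}^N\frac Nj\le40\delta N\ell.\tag{11}$$

For the overflow, divide the steps into epochs $J=\{t:\rho/2<\rho_t\le\rho\}$, for $\rho=1,\frac12,\frac14,\dots$. At most $3\ell$ epochs are nonempty. Fix one of them. It has at most $\rho N$ steps, at most $\rho N$ colors have a live cell in it, and $L\le\varepsilon N\le\rho N$.

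Consider the maximal strips of live cells within $J$ on which $g_c(t)\le0$. They contain all the overflow of the epoch. Discard those without overflow, and cut each of the others after its last cell with positive overflow. Let $A$ be the union of the resulting $m$ strips.

After the last step of each strip, the balance is $-\delta$. At the start of a strip it is at least $-a$, unless the strip begins at the first step of $J$. There are at most $\rho N$ strips of the latter kind, and their initial balances are at least $-\delta$. Telescoping along the strips gives
$$\sum_{(t,c)\in A}f_{tc}\le-(\delta-a)m+\delta\rho N+\sum_{(t,c)\in A}(\beta_t-h_{tc}).\tag{12}$$

On $A$ the balances are nonpositive, so
$$\beta_t-h_{tc}=\frac{\lambda_t(1-X_{tc})}N+\lambda_td_{tc}+\frac{\lambda_t\delta}N\Big(\frac1{\rho_t}-\frac1{r_t}\Big).$$
Apply (7) with $U=J$ and $\alpha_t=\lambda_t$, and use $12a/\mu_t\le\delta/r_t+\delta/\rho_t$. The terms in $1/r_t$ cancel. With (9) and $|A|\le(\rho N)^2$, we get
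$$\begin{aligned}\sum_{(t,c)\in A}(\beta_t-h_{tc})&\le\sum_{(t,c)\in A}\frac{2\lambda_t\delta}{N\rho_t}+4\delta|J|+16a(|J|+m+L)\\&\le16\delta\rho N+4\delta\rho N+32a\rho N+16am.\end{aligned}$$

By (12), the total overflow of the epoch is at most $22\delta\rho N$. The vertex $v$ is active before each of its steps, so $W_{vc}(t)\le12/\rho$ on $J$. Each epoch therefore contributes at most $264\delta N$ of weighted overflow.

Adding (11), the total is at most $832\delta N\ell\le\eta N$. ∎

## 5. Retirement is rare

Fix any vertex $v$. Overflow and waste are defined as above, whether or not $v$ is mixing. With sums taken over the steps of $v$ made so far, define
$$b=1-\frac qN-\sum_t\beta_t,\qquad\omega_c=\sum_tw_{tc}\quad(c\in S_v),\qquad\Omega=\sum_{(t,c)\text{ live}}W_{vc}(t)w_{tc}.$$
The number $b$ is the baseline.

In step $t$, the number $F_{vc}$ decreases by $p_cF_{vc}=h_{tc}\psi_{u_tc}$. Hence, from the end of the reserve draws onward,
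$$F_{vc}=b-g_{vc}+\omega_c\qquad(c\in S_v).\tag{13}$$

Define, from the very start of the process,
$$\Psi_v=e^{-\Omega}(1+\eta)^{-N}\prod_{c\in S_v}\big(1+W_{vc}(\eta+\omega_c)\big).$$
This is a nonnegative supermartingale starting at $1$. Indeed, the wastes of a step are determined before its draw, so Lemma 5 applies with $\theta_c=\eta+\omega_c+w_{tc}$. Also
$$1+W_{vc}(\eta+\omega_c+w_{tc})\le\big(1+W_{vc}(\eta+\omega_c)\big)e^{W_{vc}w_{tc}},$$
and the exponential factors are cancelled by the increase in $\Omega$. For the reserve draws, use $\theta_c=\eta$.

**Lemma 10.** If $v$ is mixing and $\Psi_v$ never reaches $e^{8L}$, then $v$ passes all its weight tests.

*Proof.* We show by induction that $b\ge r_v/6$ after each step, and that the test is passed. After the reserve draws, $b=r_v$.

Consider the state just after a step. The induction hypothesis and (4) give $b\ge\varepsilon/6-a\ge2\eta$. By (13) and Lemma 8, $F_{vc}\ge\eta+\omega_c$ for $c\in S_v$. So the numbers $y_c=W_{vc}(\eta+\omega_c)$ lie in $[0,1]$.

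By Lemma 9 and the bound on $\Psi_v$,
$$\sum_{c\in S_v}\log(1+y_c)\le\Omega+\eta N+8L\le3\eta N.$$
Since $\log(1+y)\ge\frac35y$ on $[0,1]$, we have $\sum_cy_c\le5\eta N$.

Balances are at least $-\delta$, so (13) also gives
$$F_{vc}\le b+\delta+\omega_c\le(1+b/\eta)(\eta+\omega_c).$$
Therefore
$$r_vN=\sum_{c\in S_v}W_{vc}F_{vc}\le(1+b/\eta)\sum_{c\in S_v}y_c\le5(b+\eta)N.$$
For every $c\in S_v$ it follows that
$$F_{vc}\ge b-\eta\ge r_v/5-2\eta\ge r_v/6.$$
This proves both claims. ∎

**Proposition 11.** For every fixed set $Q$ of $k\ge1$ vertices,
$$\Pr[\text{every vertex of }Q\text{ is mixing and retires}]\le e^{-kL}.$$
In particular, each vertex retires with probability at most $2e^{-L}$.

*Proof.* We first treat the overlap test. Put $B=(12/\varepsilon)^2$ and $\theta^\pm=\theta(\pm\frac1{4B},B)$. For each edge $uv$ of $\Gamma$, let
$$\Pi^\pm_{uv}=\prod_{c\in[N]}\frac{1+\theta^\pm W_{uc}W_{vc}}{1+\theta^\pm},$$
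stopped when $uv$ arrives, before it is processed.

No earlier draw involves both $u$ and $v$, because the graph is simple. At a draw involving $v$, apply Lemma 5 with $\theta_c=\theta^\pm W_{uc}$; its positivity condition follows from (5). Draws involving $u$ are symmetric. So both processes are nonnegative supermartingales starting at $1$.

If $uv$ fails the overlap test, then (6) shows that, for one choice of sign,
$$\log\Pi^\pm_{uv}\ge N\Big(\frac1{8B}-\frac1{16B}\Big)=\frac{N\varepsilon^2}{2304}\ge8L.$$

Together with Lemma 10, this gives every mixing vertex $v$ that retires a *witness* that reaches $e^{8L}$. If $v$ retires in a weight test, its witness is $\Psi_v$. If it retires in the overlap test for $uv$, its witness is the appropriate $\Pi_{uv}^\pm$, the same for both endpoints.

A vertex retires only once, so distinct witnesses involve disjoint vertex sets. The vertices of $Q$ have at least $k/2$ distinct witnesses, and there are at most $(2D+1)^k\le e^{kL}$ possible families of witnesses.

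Fix one such family, and stop each member when it reaches $e^{8L}$. If all members do so, their product reaches $e^{4kL}$. By Lemma 6 this has probability at most $e^{-2kL}$. A union bound over the families proves the first claim. The second follows from the case $k=1$ and Lemma 7. ∎

## 6. Proofs of the upper bounds

Each proof chooses $\Gamma$ and $L$. If $a>a_0$, then $\Delta=O(\sqrt{\Delta L})$ and the greedy algorithm suffices. For Theorem 4, one outputs a uniformly random one of its $2\Delta-1$ color classes. So assume $a\le a_0$.

### Proof of Theorem 1

Take $\Gamma=K_n$, $D=n$ and $L=\lceil10\log(2n)\rceil$. By Proposition 11, against any adaptive adversary, the probability that some vertex retires is at most $2ne^{-L}\le n^{-9}$.

If no vertex retires, every edge receives a color from $[N]$. By (1), $N$ satisfies the claimed bound. Processing an edge takes two sorts and $O(N)$ further operations.

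For the deterministic statement we use the argument of Ben-David et al. [9]. Consider the finite game of perfect information in which the adversary presents edges and the algorithm must color them properly from $[N]$. One of the two players has a deterministic winning strategy. A winning strategy for the adversary would defeat the core process with probability $1$, contrary to what we have shown. So the algorithm has a winning strategy. ∎

### Proof of Theorem 4

Let $\Gamma$ be the input graph, which is fixed in advance. Take $D=\Delta$ and $L=\lceil10\log(2\Delta)\rceil$.

Choose a uniformly random color of $[N]$ in advance, and match the edges to which the core process gives that color. An edge is colored unless one of its endpoints retires. It is therefore matched with probability at least
$$\frac{1-4e^{-L}}N=\frac1{\Delta+O(\sqrt\Delta\log^{3/2}\Delta)}.\qquad∎$$

### Proof of Theorem 3

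Again let $\Gamma$ be the input graph and $D=\Delta$. Run the core process with $L=\lceil10\log(2\Delta)+4\sqrt{\log n}\rceil$, which is within a constant factor of the parameter in the theorem.

An edge left uncolored by the core process has a retired endpoint. Color it immediately as follows, without changing the state of the core process.

- If one endpoint $u$ is active, and some color of $R_u$ is unused at both endpoints, use that color.
- Otherwise, call it a *backup edge* and color it greedily from a separate palette.

The coloring is proper. A reserve color is checked against all earlier edges. It cannot conflict with a later core edge, because $R_u\cap S_u=\emptyset$ and the retired endpoint has no later core edges.

We claim that the following two properties hold with probability at least $1-3ne^{-L^2}\ge1-n^{-9}$.

**(a)** Every vertex has fewer than $2L$ neighbors that ever retire.

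**(b)** For every vertex $v$ and every $q$-set $S\subseteq[N]$, fewer than $q$ neighbors $u$ of $v$ have $|R_u\cap S|<2L$.

By Lemma 7 and Proposition 11, (a) fails with probability at most
$$ne^{-L^2}+n\Delta^{2L}e^{-2L^2}\le2ne^{-L^2}.$$

For (b), the reserves are independent uniform $q$-sets. For fixed $S$, the variable $|R_u\cap S|$ is hypergeometric with mean $q^2/N\ge\varepsilon^2N\ge16L$. The Chernoff bound, which is valid for sampling without replacement [10], gives $\Pr[|R_u\cap S|<2L]\le e^{-2L}$. So (b) fails with probability at most
$$nN^q\Delta^qe^{-2Lq}\le ne^{-Lq}\le ne^{-L^2}.$$

Assume (a) and (b), and fix $v$. Let $S\subseteq[N]$ be a set of $q$ colors never used at $v$. Consider a backup edge $uv$ for which $u$ never retires. Colors of $R_u$ are used at $u$ only on edges to retired neighbors, so fewer than $2L$ of them are used. If $|R_u\cap S|\ge2L$, the edge would have received a reserve color. Hence $|R_u\cap S|<2L$.

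By (b), there are fewer than $q$ such edges at $v$. By (a), there are fewer than $2L\le2q$ other backup edges at $v$. The backup edges thus form a graph of maximum degree at most $3q$, which the greedy algorithm colors with at most $6q$ colors. The total is at most $N+6q=\Delta+8q$. ∎

## 7. Proof of the lower bound (Theorem 2)

The proof is a quantitative form of the pigeonhole argument of [1].

Suppose a deterministic algorithm always uses at most $\Delta-1+x$ colors, where $x$ is an integer with $1\le x\le\Delta/2$. After renaming colors in order of first use, its palette is $[\Delta-1+x]$.

Let $k=\lfloor(n-1)/2\rfloor\ge n/4\ge\Delta$. Present a $(\Delta-1)$-regular bipartite graph with sides $P$ and $P'$ of size $k$, the vertices of $P'$ arriving one at a time. Each vertex of $P$ now has exactly $x$ free colors.

A uniformly random $x$-set $C$ of colors avoids the free colors of a given vertex of $P$ with probability
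$$\prod_{i=0}^{x-1}\Big(1-\frac x{\Delta-1+x-i}\Big)\ge\Big(1-\frac x\Delta\Big)^x\ge e^{-2x^2/\Delta}.$$

Suppose $ke^{-2x^2/\Delta}\ge\Delta$. Then some $C$ avoids the free colors of $\Delta$ vertices of $P$. Present a new vertex adjacent to those vertices. Its $\Delta$ edges need distinct colors outside $C$, but only $\Delta-1$ such colors exist. This is a contradiction.

Hence $2x^2/\Delta>\log(k/\Delta)\ge\log(n/(4\Delta))$, which proves the theorem. ∎

## References

1. A. Bar-Noy, R. Motwani, J. Naor. The greedy algorithm is optimal for on-line edge coloring. *Information Processing Letters*, 1992.
2. A. Saberi, D. Wajc. The greedy algorithm is *not* optimal for on-line edge coloring. ICALP 2021. arXiv:2105.06944.
3. J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney, J. Tarnawski. Online edge coloring via tree recurrences and correlation decay. STOC 2022. arXiv:2111.00721.
4. J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring is (nearly) as easy as offline. STOC 2024. arXiv:2402.18339.
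5. J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring: sharp thresholds. FOCS 2025. arXiv:2507.21560.
6. I. R. Cohen, D. Wajc. Randomized online matching in regular graphs. SODA 2018.
7. I. R. Cohen, B. Peng, D. Wajc. Tight bounds for online edge coloring. FOCS 2019. arXiv:1904.09222.
8. Y. Azar, J. Naor, R. Rom. The competitiveness of on-line assignments. *Journal of Algorithms*, 1995.
9. S. Ben-David, A. Borodin, R. Karp, G. Tardos, A. Wigderson. On the power of randomization in on-line algorithms. *Algorithmica*, 1994.
10. W. Hoeffding. Probability inequalities for sums of bounded random variables. *Journal of the American Statistical Association*, 1963.
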